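\documentclass[10pt]{article}

\usepackage[a4paper,margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[skip=0.45\baselineskip plus 2pt,indent=0pt]{parskip}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\setlist{itemsep=2pt,topsep=4pt}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Prb}{\mathbb P}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
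\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}

\title{\Large\bfseries A Polynomial Gap between Lattice and Translative Coverings\\ by Convex Bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\theta_T(K)$ and $\theta_L(K)$ be the translative and lattice covering densities of a convex body $K\subseteq\R^n$.
The worst-case values of both are now known to be of order $n\log n$, which leaves open whether the two densities are comparable body by body.
We prove that they are not.
In every large dimension there is an origin-symmetric convex body $K$ with
\[
  \theta_T(K)\le Cn^{1/3}(\log n)^2
  \qquad\text{and}\qquad
  \theta_L(K)\ge \frac{c\sqrt n}{\log n}.
\]
Hence the largest possible ratio $\theta_L(K)/\theta_T(K)$ grows polynomially: it lies between $n^{1/6-o(1)}$ and $n^{1+o(1)}$.

The body is a rounded Voronoi cell from which a Poisson process removes small caps, subject to a rule that protects one periodic covering.
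An entropy argument shows that a lattice of small density rarely reproduces the protected configurations.
The Poisson witness method of Li and Liu then produces a hole for every such lattice.
\end{abstract}

\section{Introduction}

\subsection{Two covering densities and the comparison problem}

Let $K\subseteq\R^n$ be a convex body.
Its \emph{translative covering density} $\theta_T(K)$ is the infimum of
\[
  \vol(K)\,\limsup_{R\to\infty}\frac{|X\cap[-R,R]^n|}{(2R)^n}
\]
over all locally finite sets $X$ with $X+K=\R^n$.
Allowing only full-rank lattices $X$ gives the \emph{lattice covering density} $\theta_L(K)$.
In particular, a covering by $m$ cosets of a lattice $\Gamma$ shows that $\theta_T(K)\le m\vol(K)/\det\Gamma$.

One always has $1\le\theta_T(K)\le\theta_L(K)$.
How much is lost by the restriction to lattices is a basic question of the subject; for background, see Rogers~\cite{RogersBook}, Brass, Moser, and Pach~\cite[Chapter~1]{BMP}, and Zong~\cite{Zong}.
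We measure the loss by
\begin{align*}
  \cR^{\mathrm{conv}}(n)&\coloneqq\sup\{\theta_L(K)/\theta_T(K)\colon K\subseteq\R^n\text{ a convex body}\},\\
  \cR^{\mathrm{sym}}(n)&\coloneqq\sup\{\theta_L(K)/\theta_T(K)\colon K=-K\subseteq\R^n\text{ a convex body}\}.
\end{align*}
The problem considered here is whether these quantities stay bounded, or at least polylogarithmic, as $n\to\infty$.

Throughout, $n$ is sufficiently large, $\log$ is the natural logarithm, and all implied constants are absolute.

\subsection{Previous bounds}

The two densities agree for centrally symmetric planar bodies, by work of L.~Fejes T\'oth~\cite{LFT} and of Bambah and Rogers~\cite{BR}, and for triangles, by a theorem of Januszewski~\cite{Jan}.
Venkov~\cite{Venkov} and McMullen~\cite{McMullen} proved that a convex body which tiles by translations also tiles by a lattice.

In high dimensions, Rogers~\cite{Rogers57} proved $\theta_T(K)\le(1+o(1))n\log n$, and G.~Fejes T\'oth~\cite{GFT} showed that $O(\log n)$ cosets of a lattice suffice for this bound.
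For a single lattice, Ordentlich, Regev, and Weiss~\cite{ORW} proved $\theta_L(K)\le Cn^2$.
Li and Liu~\cite{LiLiu} lowered this to $n\log n\,(\log\log n)^{10/3+o(1)}$, and they used random slabs to construct symmetric bodies with $\theta_L(K)\ge cn\log n$.
Two later preprints of OpenAI give the universal bound $\theta_L(K)\le Cn\log n$~\cite{OAI1} and symmetric bodies with $\theta_T(K)\ge cn\log n$~\cite{OAI2}.

The two worst-case densities therefore have the same order, and comparing them gives no growth for $\cR^{\mathrm{conv}}(n)$.
The standard examples cannot give a large ratio either.
The translative density is at least $cn$ for the ball, by Coxeter, Few, and Rogers~\cite{CFR}, and for the simplex, by Wang and Xue~\cite{WangXue}.
For both bodies the ratio is thus $O(\log n)$.
In summary, these results give
\[
  1\le\cR^{\mathrm{sym}}(n)\le\cR^{\mathrm{conv}}(n)\le Cn\log n,
\]
and we know of no earlier lower bound that tends to infinity.

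\subsection{Main results}

We show that the ratio is unbounded and that its growth is polynomial.

\begin{theorem}\label{thm:main}
There is an absolute constant $c>0$ such that, for all sufficiently large $n$,
\[
  \frac{c\,n^{1/6}}{(\log n)^3}\le\cR^{\mathrm{sym}}(n)\le\cR^{\mathrm{conv}}(n)\le n^{1+o(1)}.
\]
\end{theorem}

The upper bound is immediate from~\cite{LiLiu} or~\cite{OAI1}.
The lower bound comes from the following construction.

\begin{theorem}\label{thm:body}
There are absolute constants $c,C>0$ with the following property.
For all sufficiently large $n$, there is an origin-symmetric convex body $K\subseteq\R^n$ such that
\[
  \theta_T(K)\le Cn^{1/3}(\log n)^2
  \qquad\text{and}\qquad
  \theta_L(K)\ge\frac{c\sqrt n}{\log n}.
\]
The first bound is attained by a union of $\lceil n^{1/3}(\log n)^2\rceil$ cosets of one lattice.
\end{theorem}

\begin{remark}
We do not determine the exponent of $n$ in Theorem~\ref{thm:main}, and we have no reason to think that $1/6$ is optimal.
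The theorem says nothing about the Euclidean ball.
\end{remark}

\subsection{Ideas behind the random body}

We exclude lattices by the scheme of Li and Liu~\cite[Part~II]{LiLiu}.
For a lattice $\Lambda$ and a target $y$, the points of $y+\Lambda$ in a fixed outer body are called residuals.
A Poisson process cuts the outer body, and one Poisson point in each of several slots certifies that all residuals have been removed.
Many separated targets make the covering probability so small that a net of lattices can be treated at once.

In our setting the cuts must also spare a thin translative covering.
We start with a lattice $\Gamma$ whose Voronoi cell $V$ fills a polynomial fraction of the unit ball.
At the cost of a constant factor in volume, $V$ lies in a uniformly convex body $K_0$.
A typical point of $K_0$ can then be cut off by a cap of radius $r=n^{-1/2+o(1)}$.

We superimpose $m$ shifted copies of the tiling by $V$.
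A point of space has a representative in $V$ for each copy, and these $m$ representatives form a \emph{constellation}.
We mark the points covered by a sparse Poisson family of balls, unmark every completely marked constellation, and take the convex hull of the unmarked part of $K_0$.
The $m$ cosets cover space with the resulting body, whatever the Poisson process does.

Removing one residual has probability $e^{-O(nr)}$, and exponentially many independent targets are available.
This permits about $1/r$ residuals per target, which explains the bound $n^{1/2-o(1)}$ for lattices.

\subsection{Ideas behind the rigidity estimate}

The argument above fails at a target whose residuals approximate a whole constellation.
We must show that such targets are rare for every lattice $\Lambda$ in question.
This is where the group structure of $\Lambda$ enters.

If they were common, then many vectors in many cosets of $\Gamma$ would lie close to $\Lambda$.
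We add independent copies of these vectors.
Each doubling of the number of summands raises the entropy by about $\frac n2\log2$, which matches the growth of the available volume.
The sum also remembers which cosets were used, and this adds entropy of order $m$.
There are not enough points of $\Lambda$ to carry the surplus.

The error in this calculation is about $nr/\sqrt m$, because the partial sums of a constellation have length about $\sqrt m$.
Requiring the error to be smaller than $m$ leads to $m=n^{1/3+o(1)}$.

\subsection{Organization}

Part~I proves the rigidity estimate.
Section~\ref{sec:tools} contains notation and external results.
Section~\ref{sec:reference} chooses the lattice $\Gamma$ and its shifts, and Section~\ref{sec:smooth} bounds Gaussian sums over the competing lattices.
The entropy argument is in Section~\ref{sec:rigidity}.

Part~II constructs the body in Section~\ref{sec:body}.
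Section~\ref{sec:targets} selects targets for a given lattice, and Section~\ref{sec:witness} turns them into holes.
Section~\ref{sec:net} treats all lattices simultaneously.
Section~\ref{sec:proofs} deduces Theorems~\ref{thm:body} and~\ref{thm:main}.

\part{A periodic arrangement that lattices cannot imitate}

\section{Tools for the rigidity estimate}\label{sec:tools}

\subsection{Gaussians and lattices}

Let $B$ be the closed Euclidean unit ball, let $B(x,\rho)\coloneqq x+\rho B$, and put $[m]\coloneqq\{1,\ldots,m\}$.
Set $\kappa\coloneqq\vol(B)$ and $\omega\coloneqq(2\pi e/n)^{n/2}$.
By Stirling's formula, $\kappa\le\omega\le n\kappa$.
The following parameters are fixed for the whole paper:
\begin{equation}\label{eq:parameters}
  d\coloneqq n^{-3}\kappa,\qquad
  m\coloneqq\lceil n^{1/3}(\log n)^2\rceil,\qquad
  r\coloneqq\frac{3\log n}{\sqrt n},\qquad
  D\coloneqq4\sqrt r,\qquad
  \ell\coloneqq1000.
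\end{equation}

Let $\varphi_s$ be the density of the centered Gaussian on $\R^n$ with covariance $(s/n)I$.
Then $\varphi_s*\varphi_t=\varphi_{s+t}$ and
\begin{equation}\label{eq:loggauss}
  -\log\bigl(\omega\varphi_s(x)\bigr)=\frac n2\Bigl(\log s-1+\frac{|x|^2}s\Bigr).
\end{equation}
For $\rho>0$ and $a\in\R^n$, it follows that
\begin{equation}\label{eq:lens}
  \mathbf 1_{\rho B}\le e^{n(\rho^2-1)/2}\,\omega\varphi_1
  \qquad\text{and}\qquad
  \vol\bigl(B\cap(\rho B-a)\bigr)\le e^{n(\rho^2-1)/2}\,\omega^2\varphi_2(a).
\end{equation}

All lattices have full rank.
For a lattice $\Lambda$ with dual $\Lambda^*$, Poisson summation gives
\begin{equation}\label{eq:poisson}
  f_{\Lambda,s}(y)\coloneqq\det\Lambda\sum_{\lambda\in\Lambda}\varphi_s(y+\lambda)
  =\sum_{\xi\in\Lambda^*}e^{-2\pi^2s|\xi|^2/n}\cos\bigl(2\pi\langle\xi,y\rangle\bigr).
\end{equation}
So a periodized Gaussian is largest at the origin, and $f_{\Lambda,s}(0)$ is nonincreasing in $s$.
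If $y$ is uniform on $\R^n/\Lambda$ and $h\ge0$ is measurable, then
\begin{equation}\label{eq:unfold}
  \E\sum_{\lambda\in\Lambda}h(y+\lambda)=\frac1{\det\Lambda}\int_{\R^n}h.
\end{equation}
If $\Lambda+B=\R^n$, then the Voronoi cell of $\Lambda$ lies in $B$.
Comparing volumes gives
\begin{equation}\label{eq:count}
  |(y+\Lambda)\cap\rho B|\le(\rho+1)^n\kappa/\det\Lambda\qquad\text{for all }y\in\R^n.
\end{equation}
The competing lattices will belong to the family
\[
  \cL\coloneqq\{\Lambda\colon\Lambda+B=\R^n\text{ and }\det\Lambda\ge n^{-4}\kappa\}.
\]

\subsection{External results}

We use two facts about a random lattice with the $\mathrm{SL}_n(\R)$-invariant distribution.
The first is Siegel's mean value theorem~\cite{Siegel}.
The second is a special case of a theorem of Ordentlich, Regev, and Weiss~\cite[Theorem~1.2]{ORW}.
They show that the covering density of such a lattice exceeds $M$ with probability at most $c_1e^{-c_2M/n^2}$ for $c_3n^2\le M\le c_4n^3$, and we take $M=n^{5/2}$.

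\begin{theorem}\label{thm:external}
Let $\Gamma$ be an invariantly distributed random lattice of determinant $d$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item For every measurable $h\ge0$, one has $\E\sum_{\gamma\in\Gamma\setminus\{0\}}h(\gamma)=d^{-1}\int h$.
\item With probability $1-o(1)$, one has $\Gamma+B=\R^n$.
\end{enumerate}
\end{theorem}

We also use Gaussian concentration and a consequence of the bounded differences inequality; see~\cite[Theorems~5.6 and~6.2]{BLM}.

\begin{lemma}\label{lem:concentration}
Let $t\ge0$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $G$ has density $\varphi_1$ and $F$ is $L$-Lipschitz, then $\Prb[F(G)-\E F(G)\ge t]\le e^{-nt^2/(2L^2)}$.
\item If $\varepsilon_k$ are independent uniform signs and $e_k\in\R^n$ satisfy $\sum_k|e_k|^2\le v$, then
$\Prb[|\sum_k\varepsilon_ke_k|\ge\sqrt v+t]\le e^{-t^2/(2v)}$.
\end{enumerate}
\end{lemma}

\subsection{Entropy}

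We write $H$ for Shannon entropy.
It is applied only to random variables with finitely many values.

\begin{lemma}\label{lem:entropy}
Let $S$ have law $\nu$ on a countable set, and let $h$ be a positive function on that set.
\begin{enumerate}[label=\textup{(\roman*)}]
\item One has $H(S)\le-\E\log h(S)+\log\sum h$.
\item Suppose that $\sum\nu^2/h\le e^\tau$.
Then $H(S)\ge-\E\log h(S)-\tau$.
If every fiber of a map $\pi$ has $h$-mass at most $\alpha$, then also $H(\pi(S))\ge-\log\alpha-\tau$.
\end{enumerate}
\end{lemma}

\begin{proof}
Jensen's inequality gives $\E\log(h/\nu)(S)\le\log\sum h$ and $\E\log(\nu/h)(S)\le\log\sum\nu^2/h$.
These are the first two assertions.
With $h=1$, the second one says that entropy is at least the negative logarithm of the collision probability.
By Cauchy--Schwarz on each fiber, the collision probability of $\pi(S)$ is at most $\alpha e^\tau$.
\end{proof}

The next lemma is an entropy form of the sum--difference substitution that Regev and Stephens-Davidowitz~\cite{RSD} use for Gaussian sums.
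Related inequalities in torsion-free groups were proved by Tao~\cite{Tao}.

\begin{lemma}\label{lem:doubling}
Let $X$ and $X'$ be independent copies of a symmetric random element of a torsion-free abelian group $\cG$.
Then
\[
  H(X+X')\ge H(X)+\tfrac12H(X+X'\bmod2\cG).
\]
\end{lemma}

\begin{proof}
The pair $(X+X',X-X')$ determines $(X,X')$, so it has entropy $2H(X)$.
Its two components have the same law.
They are congruent modulo $2\cG$, so their mutual information is at least $H(X+X'\bmod2\cG)$.
Hence $2H(X)\le2H(X+X')-H(X+X'\bmod2\cG)$.
\end{proof}

\section{The reference lattice and its shifts}\label{sec:reference}

This section fixes the periodic set of translations used in Theorem~\ref{thm:body}.
Both the lattice and the shifts are chosen at random and then frozen.

\subsection{The reference lattice}

\begin{proposition}\label{prop:Gamma}
There is a lattice $\Gamma$ of determinant $d$, with Voronoi cell $V$, such that
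\begin{equation}\label{eq:Gamma}
  \tfrac14B\subseteq V\subseteq B
  \qquad\text{and}\qquad
  \sum_{\xi\in\Gamma^*\setminus\{0\}}e^{-6\pi^2|\xi|^2/n}\le2(e/3)^{n/2}.
\end{equation}
\end{proposition}

\begin{proof}
Take $\Gamma$ as in Theorem~\ref{thm:external}.
With probability $1-o(1)$ we have $V\subseteq B$.
The expected number of nonzero lattice points in $\frac12B$ is $n^32^{-n}$, so $\frac14B\subseteq V$ with probability $1-o(1)$.
The sum in \eqref{eq:Gamma} equals $f_{\Gamma,3}(0)-1$.
By Siegel's theorem, its mean is $d\varphi_3(0)\le(e/3)^{n/2}$.
Markov's inequality shows that the required bound holds with probability at least $1/2$.
\end{proof}

Fix such a lattice $\Gamma$.
Its nonzero vectors have length at least $1/2$, and
\begin{equation}\label{eq:Gamma-flat}
  f_{\Gamma,s}(y)\le2\qquad\text{for all }s\ge3\text{ and }y\in\R^n.
\end{equation}

\subsection{A collision estimate for sums of cosets}

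Given $s_1,\ldots,s_\ell\in\R^n$, place the weight $d\varphi_2$ on each coset $s_j+\Gamma$.
Let $\mathsf w$ be the convolution of these $\ell$ discrete measures, and put
\[
  \chi(s_1,\ldots,s_\ell)\coloneqq\sum_{S\in s_1+\cdots+s_\ell+\Gamma}\frac{\mathsf w(S)^2}{d\varphi_{2\ell}(S)}.
\]
This quantity compares $\mathsf w$ with the Gaussian weight of the correct variance.
The tail estimate in the next proof follows Banaszczyk~\cite{Ban}.

\begin{lemma}\label{lem:collision}
If $s_1,\ldots,s_\ell$ are independent and uniform modulo $\Gamma$, then $\E\chi(s_1,\ldots,s_\ell)\le2^{\ell+1}$.
\end{lemma}

\begin{proof}
Expand $\mathsf w(S)^2$ as a sum over pairs of tuples $(a_j)$ and $(a_j+\gamma_j)$, where $a_j\in s_j+\Gamma$, $\gamma_j\in\Gamma$, and $\sum_j\gamma_j=0$.
By \eqref{eq:unfold}, the expectation turns the sum over $(a_j)$ into $d^{-\ell}$ times an integral.
We evaluate it using
\[
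  \varphi_2(a)\varphi_2(a+\gamma)=\varphi_4(\gamma)\varphi_1(a+\gamma/2)
  \qquad\text{and}\qquad
  \int_{\R^n}\frac{\varphi_\ell}{\varphi_{2\ell}}=\frac1{\varphi_{4\ell}(0)}.
\]
Let $V^*$ be the Voronoi cell of $\Gamma^*$, which has volume $1/d$.
Orthogonality of characters gives
\begin{equation}\label{eq:chi-mean}
  \E\chi=\frac1{d\varphi_{4\ell}(0)}\sum_{\gamma_1+\cdots+\gamma_\ell=0}\ \prod_{j=1}^\ell d\varphi_4(\gamma_j)
  =\frac1{\varphi_{4\ell}(0)}\int_{V^*}F(w)^\ell\dd w,
\end{equation}
where
\[
  F(w)\coloneqq\sum_{\gamma\in\Gamma}d\varphi_4(\gamma)e^{2\pi i\langle\gamma,w\rangle}
  =\sum_{\xi\in\Gamma^*}e^{-8\pi^2|w-\xi|^2/n}.
\]

For $w\in V^*$ and $\xi\in\Gamma^*\setminus\{0\}$ we have $|w-\xi|\ge|\xi|/2$.
By \eqref{eq:Gamma}, and because a periodized Gaussian is largest at the origin,
\[
  \sum_{\xi\ne0}e^{-8\pi^2|w-\xi|^2/n}
  \le\max_{\xi\ne0}e^{-\pi^2|\xi|^2/(2n)}\sum_{\xi}e^{-6\pi^2|\xi|^2/n}
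  \le2\bigl(2(e/3)^{n/2}\bigr)^{1/12}\le e^{-n/250}.
\]
Since $\ell=1000$, we get $F(w)^\ell\le2^\ell(e^{-8\pi^2\ell|w|^2/n}+e^{-4n})$ on $V^*$.
The first term has integral $\varphi_{4\ell}(0)$ over $\R^n$.
Also
\[
  \frac1{d\varphi_{4\ell}(0)}=\frac\omega d\Bigl(\frac{4\ell}e\Bigr)^{n/2}\le n^4e^{3.7n}.
\]
Thus \eqref{eq:chi-mean} is at most $2^\ell(1+n^4e^{-0.3n})$.
\end{proof}

\subsection{Shifts and constellations}

Given $t_1,\ldots,t_m\in\R^n$, a \emph{constellation} is a tuple $(z_1,\ldots,z_m)\in B^m$ for which the points $z_j+t_j$ are all congruent modulo $\Gamma$.
Thus $z_j-z_i\in t_i-t_j+\Gamma$.
The constellations form a compact subset of $B^m$.

\begin{proposition}\label{prop:shifts}
There are $t_1,\ldots,t_m\in\R^n$ with the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $k\in\Z^m\setminus\{0\}$ and $\|k\|_\infty\le n$, then $\dist(\sum_jk_jt_j,\Gamma)>1/2$.
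\item If $i\ne j$, then $f_{\Gamma,2}(t_i-t_j)\le n$.
\item For all distinct $i,j_1,\ldots,j_\ell$ and all choices of signs, $\chi\bigl(\pm(t_i-t_{j_1}),\ldots,\pm(t_i-t_{j_\ell})\bigr)\le n^\ell$.
\item For every constellation and every $J\subseteq[m]$, one has $|\sum_{j\in J}z_j|\le3\sqrt{m\log n}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose the $t_j$ independently and uniformly in $V$.
We show that each property fails with probability $o(1)$.

For $k\ne0$, the point $\sum_jk_jt_j$ is uniform modulo $\Gamma$.
So (i) fails with probability at most $(2n+1)^mn^32^{-n}$.
Each quantity in (ii) has mean one, so (ii) fails with probability at most $m^2/n$.
The $\ell$ arguments in (iii) are independent and uniform modulo $\Gamma$.
By Lemma~\ref{lem:collision}, (iii) fails with probability at most $2^{2\ell+1}m^{\ell+1}n^{-\ell}$.

For (iv), fix $w\in B$ and a nonempty $J\subseteq[m]$.
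Count the tuples $(z_j)_{j\in J}$ with
\[
  z_j\in(w-t_j+\Gamma)\cap(1+1/n)B
  \qquad\text{and}\qquad
  \Bigl|\sum_{j\in J}z_j\Bigr|^2>8m\log n.
\]
By \eqref{eq:lens} we have $\mathbf 1_{(1+1/n)B}\le e^2\omega\varphi_1$.
If $G$ has density $\varphi_{|J|}$, then $\E e^{n|G|^2/(4|J|)}=2^{n/2}$.
By \eqref{eq:unfold}, the expected count is therefore at most
\[
  (e^2\omega/d)^{|J|}\,\Prb\bigl[|G|^2>8m\log n\bigr]\le(e^2n^4)^m2^{n/2}n^{-2n}.
\]
Sum this over all $J$ and over a $1/n$-net of $B$ with at most $(3n)^n$ points $w$.
The total is $o(1)$.

Every constellation satisfies $z_j\in w-t_j+\Gamma$ for some $w\in V\subseteq B$.
Moving $w$ to the net translates all $z_j$ by a vector of length at most $1/n$.
So, with probability $1-o(1)$, all sums in (iv) have length at most $\sqrt{8m\log n}+m/n\le3\sqrt{m\log n}$.
\end{proof}

We fix these shifts from now on.

\section{Gaussian sums over covering lattices}\label{sec:smooth}

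The entropy argument needs an upper bound for the Gaussian mass of an arbitrary lattice in $\cL$.
The direct bound $f_{\Lambda,s}(0)\le e^{n/(2s)}$ is too weak at $s\approx m$, and we improve it by iteration.
The gradient bound in the proof is the flat case of Hamilton's estimate for the heat equation~\cite{Hamilton}.

\begin{lemma}\label{lem:smooth}
If $\Lambda\in\cL$ and $s\ge12\log n$, then $f_{\Lambda,s}(0)\le e^{100}$.
\end{lemma}

\begin{proof}
Put $\psi(s)\coloneqq\log f_{\Lambda,s}(0)$.
Fix $s\ge6\log n$, and let $u\coloneqq\psi(s)-\log f_{\Lambda,s}$.
Then $u\ge0=u(0)$.
The function $u(y)-n|y|^2/(2s)$ is concave, because it is the negative logarithm of a sum of exponentials of affine functions.
Hence
\[
  0\le u(y+x)\le u(y)+\langle\nabla u(y),x\rangle+\frac{n|x|^2}{2s}.
\]
Taking $y=0$ gives $u\le n/(2s)$ on $B$.
The Voronoi cell of $\Lambda$ lies in $B$, and $f_{\Lambda,s}$ has mean one on it, so $\psi(s)\le n/(2s)\le n$.
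Minimizing over $x$ instead gives $|\nabla u|^2\le2nu/s$.
Thus $\sqrt u$ is $\sqrt{n/(2s)}$-Lipschitz.

Let $G$ have density $\varphi_1$, and put $\bar\mu\coloneqq\E\sqrt{u(G)}$.
By Lemma~\ref{lem:concentration}, each one-sided deviation of $\sqrt{u(G)}$ from $\bar\mu$ by $t$ has probability at most $e^{-st^2}$.

Suppose that $\psi(s)\ge100$.
By Markov's inequality, $f_{\Lambda,s}\le2$ on at least half of the Voronoi cell.
Since $\varphi_1\ge1/\omega$ on $B$,
\[
  \Prb[u(G)\ge\psi(s)-1]\ge\frac{\det\Lambda}{2\omega}>n^{-6}\ge e^{-s}.
\]
Therefore $\bar\mu\ge\sqrt{\psi(s)-1}-1\ge\frac56\sqrt{\psi(s)}$.
The lower tail now gives
\[
  \Prb[u(G)\le\psi(s)/4]\le e^{-s\psi(s)/9}\le e^{-\psi(s)/4}.
\]
It follows that
\[
  e^{\psi(s+1)}=\E f_{\Lambda,s}(G)=e^{\psi(s)}\,\E e^{-u(G)}\le2e^{3\psi(s)/4}\le e^{4\psi(s)/5}.
\]
So each unit step multiplies $\psi$ by at most $4/5$ as long as $\psi\ge100$.
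Starting from $\psi(6\log n)\le n$, the value drops below $100$ within $\lceil5\log n\rceil$ steps.
Monotonicity of $\psi$ finishes the proof.
\end{proof}

\section{Proof of the rigidity estimate}\label{sec:rigidity}

Let $\Lambda\in\cL$ and $i\in[m]$.
Let $M_{\Lambda,i}$ be the set of $x\in B$ for which some constellation $(z_1,\ldots,z_m)$ satisfies
\begin{equation}\label{eq:matched}
  |z_i-x|\le r
  \qquad\text{and}\qquad
  \dist\bigl(z_j,(x+\Lambda)\cap B\bigr)\le D\quad\text{for every }j\in[m].
\end{equation}
This set is compact.
Put $M_\Lambda\coloneqq\bigcup_iM_{\Lambda,i}$.

\begin{theorem}\label{thm:rigidity}
Every $\Lambda\in\cL$ satisfies $\vol(M_\Lambda)\le n^{-5}\kappa$.
\end{theorem}

\begin{proof}
Suppose not, and fix $i$ with $\vol(M_{\Lambda,i})\ge n^{-6}\kappa$.
We build two coupled random walks, one on cosets of $\Gamma$ and one on $\Lambda$.
We bound the entropy of the first from below and transfer the bound to the second, where it contradicts Lemma~\ref{lem:smooth}.
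Put
\[
  s_j\coloneqq t_i-t_j
  \qquad\text{and}\qquad
  \sigma\coloneqq100\,n^{1/3}\sqrt{\log n}.
\]
Note that $\sigma\log n=o(m)$.

\medskip\noindent\emph{Close pairs.}
For $j\ne i$, let $E_j$ be the set of $x\in B$ for which there is a pair $(a,\lambda)\in(s_j+\Gamma)\times\Lambda$ with
\begin{equation}\label{eq:pair}
  |a-\lambda|\le2D,\qquad|x+\lambda|\le1,\qquad|x+a|^2\le1+\sigma/n.
\end{equation}
Such pairs satisfy $|\lambda|\le2$ and $|a|\le3$, so only finitely many occur.

Take $x\in M_{\Lambda,i}$ and a constellation as in \eqref{eq:matched}.
Apply Proposition~\ref{prop:shifts}(iv) to the set of $j$ with $\langle z_j,x-z_i\rangle>12r\sqrt{(\log n)/m}$.
It shows that this set has at most $m/4$ elements.
For any other $j\ne i$, put $a\coloneqq z_j-z_i$, and choose $\lambda\in\Lambda$ with $x+\lambda\in B\cap B(z_j,D)$.
Then $|a-\lambda|\le D+r\le2D$ and
\[
  |x+a|^2=|z_j+(x-z_i)|^2\le1+24r\sqrt{\frac{\log n}m}+r^2\le1+\frac\sigma n.
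\]
So every point of $M_{\Lambda,i}$ lies in at least $3m/4-1$ of the sets $E_j$.
By averaging, at least $m/3$ indices $j\ne i$ satisfy $\vol(E_j)\ge\frac14\vol(M_{\Lambda,i})\ge n^{-7}\kappa$.
From these indices form $b\coloneqq\lfloor m/(3\ell)\rfloor$ disjoint \emph{batches} of size $\ell$, and let $J$ be their union.

For $j\in J$, choose $x$ uniformly in $E_j$.
Let $(a_j,\lambda_j)$ be the first pair satisfying \eqref{eq:pair} in a fixed enumeration.
By \eqref{eq:lens} and $\omega\le n\kappa=n^4d$,
\begin{equation}\label{eq:domination}
  \Prb[\lambda_j=\lambda]\le n^8\omega\varphi_2(\lambda)
  \qquad\text{and}\qquad
  \Prb[a_j=a]\le n^8e^{\sigma/2}\omega\varphi_2(a)\le e^\sigma d\varphi_2(a).
\end{equation}
Put $u_j\coloneqq\E|a_j|^2$ and $v_j\coloneqq\E|\lambda_j|^2$, and let $\bar u$ and $\bar v$ be their averages over $J$.
The first bound in \eqref{eq:domination} and formula \eqref{eq:loggauss} give
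\[
  H(\lambda_j)\ge\frac n2\Bigl(\log2-1+\frac{v_j}2\Bigr)-8\log n.
\]
By Proposition~\ref{prop:shifts}(ii), the function $\omega\varphi_2$ has mass at most $n^5$ on $s_j+\Gamma$.
So Lemma~\ref{lem:entropy}(i) gives
\[
  H(a_j)\le\frac n2\Bigl(\log2-1+\frac{u_j}2\Bigr)+5\log n.
\]
Consequently,
\begin{equation}\label{eq:conditional}
  H(\lambda_j\mid a_j)\ge H(\lambda_j)-H(a_j)\ge\frac n4(v_j-u_j)-13\log n.
\end{equation}

\medskip\noindent\emph{One block.}
Let $\cG\coloneqq\Gamma\times\Z^J$, and define $\iota\colon\cG\to\R^n$ by $\iota(\gamma,k)\coloneqq\gamma+\sum_jk_js_j$.
A \emph{block} consists of a uniformly random batch $I$ and, for each $j\in I$, a uniform sign $\varepsilon_j$ and a copy of $(a_j,\lambda_j)$, all chosen independently.
Writing $\mathbf e_j$ for the unit vectors of $\Z^J$, set
\[
  S\coloneqq\sum_{j\in I}\varepsilon_ja_j,\qquad
  X\coloneqq\sum_{j\in I}\varepsilon_j(a_j-s_j,\mathbf e_j)\in\cG,\qquad
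  L\coloneqq\sum_{j\in I}\varepsilon_j\lambda_j\in\Lambda.
\]
Then $\iota(X)=S$, the variables $X$ and $L$ are symmetric, $\E|S|^2=\ell\bar u$, and $\E|L|^2=\ell\bar v$.

Condition on $I$ and the signs.
By \eqref{eq:domination}, the law $\nu$ of $S$ is at most $e^{\ell\sigma}\mathsf w$, where $\mathsf w$ is the convolution associated with $(\varepsilon_js_j)_{j\in I}$.
Proposition~\ref{prop:shifts}(iii) gives
\[
  \sum\frac{\nu^2}{d\varphi_{2\ell}}\le e^{2\ell\sigma}n^\ell\le e^{3\ell\sigma}.
\]
The mass of $d\varphi_{2\ell}$ on any coset $w+2\Gamma$ equals $2^{-n}f_{\Gamma,\ell/2}(w/2)$, which is at most $2^{1-n}$ by \eqref{eq:Gamma-flat}.
Apply Lemma~\ref{lem:entropy}(ii) with $h=d\varphi_{2\ell}\le\omega\varphi_{2\ell}$, and average over $I$ and the signs.
We obtain
\begin{align}
  H(X)\ge H(S\mid I,\varepsilon)&\ge\frac n2\Bigl(\log(2\ell)-1+\frac{\bar u}2\Bigr)-3\ell\sigma,\label{eq:block}\\
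  H(S\bmod2\Gamma\mid I,\varepsilon)&\ge n\log2-4\ell\sigma.\label{eq:block-parity}
\end{align}

\medskip\noindent\emph{Doubling.}
Let $(X_p,L_p)$ be the sum of the pairs $(X,L)$ over $2^p$ independent blocks.
Let $\pi_p$ be the $\Z^J$-component of $X_p$ modulo $2$.
The batches of the blocks determine $\pi_p$.
Condition on the batch and signs of the first block and on all the other blocks.
The remaining entropy of $X_p\bmod2\cG$ is the left side of \eqref{eq:block-parity}.
Hence
\[
  H(X_p\bmod2\cG)\ge H(\pi_p)+n\log2-4\ell\sigma.
\]
For $p\ge1$, Lemma~\ref{lem:doubling} now gives
\begin{equation}\label{eq:step}
  H(X_p)\ge H(X_{p-1})+\frac n2\log2-2\ell\sigma+\frac12H(\pi_p).
\end{equation}

Choose $P$ with $m\le2^P<2m$, and put $s\coloneqq2^{P+1}\ell$ and $k\coloneqq\lfloor b/2\rfloor$.
The variable $\pi_P$ records which batches occur an odd number of times.
It is a sum of independent variables, so its entropy is at least that of the corresponding sum over the first $k$ blocks.
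Two independent copies of the latter agree only if their $2k$ batches can be split into equal pairs.
This has probability at most $(2k-1)!!\,b^{-k}\le(k/b)^k\le2^{-k}$.
Thus $H(\pi_P)\ge k\log2$.
Summing \eqref{eq:step} over $1\le p\le P$ and using \eqref{eq:block}, we find
\begin{equation}\label{eq:X-entropy}
  H(X_P)\ge\frac n2\Bigl(\log s-1+\frac{\bar u}2\Bigr)+\frac k2\log2-O(\sigma\log n).
\end{equation}

\medskip\noindent\emph{Transfer to the lattice.}
The $\Z^J$-component of $X_P$ has $\ell_1$-norm at most $2\ell m\le n/2$.
By Proposition~\ref{prop:shifts}(i) and the minimum distance of $\Gamma$, distinct values of $X_P$ have images under $\iota$ at distance at least $1/2$.
These images lie in $6\ell mB$.
So $X_P$ takes at most $(24\ell m+1)^n\le n^n$ values.

Conditionally on everything except the signs, $\iota(X_P)-L_P$ is a randomly signed sum of at most $2\ell m$ vectors of length at most $2D$.
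The sum of their squared lengths is at most $8\ell mD^2\le n^{-1/7}$.
Lemma~\ref{lem:concentration}(ii) gives
\[
  \Prb\bigl[|\iota(X_P)-L_P|\ge1/4\bigr]\le\exp(-n^{1/7}/128).
\]
Outside this event, $X_P$ is the unique possible value whose image is nearest to $L_P$.
By Fano's inequality,
\begin{equation}\label{eq:fano}
  H(X_P\mid L_P)\le\log2+\exp(-n^{1/7}/128)\,n\log n\le1.
\end{equation}

In each batch $I$, fix an index $j(I)$ maximizing $H(\lambda_j\mid a_j)$.
Condition on all the variables in all the blocks, except for $\lambda_{j(I)}$ in the first block.
This determines $X_P$, and $L_P$ then determines the missing variable.
By \eqref{eq:conditional},
\begin{equation}\label{eq:L-given-X}
  H(L_P\mid X_P)\ge\frac n4(\bar v-\bar u)-13\log n.
\end{equation}
Insert \eqref{eq:X-entropy}, \eqref{eq:fano}, and \eqref{eq:L-given-X} into the identity
$H(L_P)=H(X_P)+H(L_P\mid X_P)-H(X_P\mid L_P)$.
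The result is
\[
  H(L_P)\ge\frac n2\Bigl(\log s-1+\frac{\bar v}2\Bigr)+\frac k2\log2-O(\sigma\log n).
\]

On the other hand, $L_P$ takes values in $\Lambda$, and $\E|L_P|^2=2^P\ell\bar v=s\bar v/2$.
By Lemma~\ref{lem:smooth}, the function $\omega\varphi_s$ has mass at most $e^{100}n^5$ on $\Lambda$.
Lemma~\ref{lem:entropy}(i) and \eqref{eq:loggauss} give
\[
  H(L_P)\le\frac n2\Bigl(\log s-1+\frac{\bar v}2\Bigr)+O(\log n).
\]
The last two displays imply $k=O(\sigma\log n)=o(m)$.
This contradicts $k\ge m/(7\ell)$.
\end{proof}

\part{Excluding thin lattice coverings}

\section{Construction of the body}\label{sec:body}

We first round the tile $V$ so that its boundary layer can be cut locally.
We then make the random cuts.

\subsection{A uniformly convex outer body}

Let $\|\cdot\|_V$ be the norm with unit ball $V$.
Put $\eta\coloneqq1/\log n$, and let $K_0$ be the unit ball of the norm
\[
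  \|x\|\coloneqq\bigl((1-\eta)\|x\|_V^2+\eta|x|^2\bigr)^{1/2}.
\]
Set $\beta\coloneqq(1-4(\log n)/n)^{1/2}$, so that $\beta^n\le n^{-2}$.

\begin{lemma}\label{lem:outer}
One has $\frac14B\subseteq V\subseteq K_0\subseteq B$ and $\vol(K_0)\le e^3d$.
Moreover, if $x\in\conv\bigl(K_0\setminus B(x,2r/3)\bigr)$, then $x\in\beta K_0$.
\end{lemma}

\begin{proof}
The inclusions follow from \eqref{eq:Gamma} and $|x|\le\|x\|\le\|x\|_V$.
Let $\vartheta$ be uniform on the unit sphere.
The weighted arithmetic--geometric mean inequality gives $\|\vartheta\|\ge\|\vartheta\|_V^{1-\eta}$.
By polar integration and Jensen's inequality,
\[
  \vol(K_0)=\kappa\,\E\|\vartheta\|^{-n}\le\kappa\bigl(\E\|\vartheta\|_V^{-n}\bigr)^{1-\eta}=\kappa^\eta d^{1-\eta}=e^3d.
\]

Now let $x=\sum_k\alpha_kz_k$ be a convex combination of points $z_k\in K_0$ with $|z_k-x|\ge2r/3$.
The function $\|\cdot\|_V^2$ is convex, and $|x|^2=\sum_k\alpha_k|z_k|^2-\sum_k\alpha_k|z_k-x|^2$.
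Hence $\|x\|^2\le1-\eta(2r/3)^2=\beta^2$.
\end{proof}

\subsection{Random cuts with protected constellations}

Put $\Delta\coloneqq1/100$ and $\zeta\coloneqq e^{-200nr}$.
Let $\Pi$ be a Poisson process on $2B$ with intensity measure
\[
  \mu\coloneqq\frac{\zeta}{\Delta^n\kappa}\,\vol.
\]
The \emph{marked set} is
\[
  \Omega\coloneqq\bigcup_{p\in\Pi}\bigl(B(p,\Delta)\cup B(-p,\Delta)\bigr).
\]
Let $\cC$ be the set of all members of constellations that belong to $\Omega^m$.
Since $\Pi$ is finite, both $\Omega$ and $\cC$ are compact.
Define
\begin{equation}\label{eq:body}
  U\coloneqq\operatorname{int}(\Omega)\setminus(\cC\cup-\cC)
  \qquad\text{and}\qquad
  K_\Pi\coloneqq\conv(K_0\setminus U).
\end{equation}
Equivalently, $K_\Pi$ is obtained from $K_0$ by imposing every symmetric slab that removes only points of $U$.

\begin{proposition}\label{prop:cover}
For every realization of $\Pi$, the set $K_\Pi$ is an origin-symmetric convex body contained in $K_0$, and
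\[
  \bigcup_{j=1}^m(t_j+\Gamma+K_\Pi)=\R^n.
\]
With probability $1-o(1)$, one has $\vol(K_\Pi)\ge d/2$.
\end{proposition}

\begin{proof}
Given $w\in\R^n$, choose $z_j\in V\cap(w-t_j+\Gamma)$ for each $j$.
These points form a constellation.
Either some $z_j$ lies outside $\Omega$, or all of them lie in $\cC$.
In both cases some $z_j$ belongs to $V\setminus U\subseteq K_\Pi$, and then $w\in t_j+\Gamma+K_\Pi$.

The set $K_0\setminus U$ is compact and symmetric, and so is its convex hull.
The covering just found shows that $K_\Pi$ has positive volume.

Finally, a fixed point lies in $\Omega$ with probability at most $2\zeta$.
By Markov's inequality, $\vol(V\cap\Omega)\le d/2$ with probability at least $1-4\zeta$.
Since $V\setminus\Omega\subseteq K_\Pi$, the last assertion follows.
\end{proof}

\section{Good targets for a given lattice}\label{sec:targets}

Put
\[
  q\coloneqq10^{-6}\frac{\sqrt n}{\log n}
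  \qquad\text{and}\qquad
  \cL_q\coloneqq\{\Lambda\colon\Lambda+B=\R^n\text{ and }\det\Lambda\ge d/q\}.
\]
Then $\cL_q\subseteq\cL$.
In this section and the next we fix $\Lambda\in\cL_q$.
All estimates are uniform in $\Lambda$.

The difference of two members of a constellation lies in the symmetric set
\[
  \cA\coloneqq\{0\}\cup\bigcup_{i\ne j}(t_i-t_j+\Gamma).
\]
By \eqref{eq:count} and $m^2\le n$,
\begin{equation}\label{eq:A-count}
  |\cA\cap3B|\le n^44^n
  \qquad\text{and}\qquad
  |\Lambda\cap2B|\le n^43^n.
\end{equation}
For a \emph{target} $y\in\R^n/\Lambda$, define
\[
  Z(y)\coloneqq(y+\Lambda)\cap K_0,\qquad
  Z^\pm(y)\coloneqq Z(y)\cup-Z(y),\qquad
  Y(y)\coloneqq\bigl(Z^\pm(y)+\cA\bigr)\cap(1+r)B.
\]
The points of $Z(y)$ are the \emph{residuals} of $y$.
The set $Y(y)$ is symmetric and contains $Z^\pm(y)$.
We call $y$ \emph{good} if the following conditions hold.
\begin{enumerate}[label=\textup{(G\arabic*)}]
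\item $|Z(y)|\le100q$.
\item The coset $y+\Lambda$ misses both $(\beta+4n^{-2})K_0$ and $(1+4n^{-2})K_0\setminus K_0$.
\item $|Y(y)|\le e^{2nr}$.
\item $Z^\pm(y)\cap M_\Lambda=\varnothing$.
\item $\dist(x+x',\cA)>2D$ for all $x,x'\in Z(y)$.
\end{enumerate}

\begin{lemma}\label{lem:good}
A uniformly random target is good with probability at least $1/2$.
\end{lemma}

\begin{proof}
We use \eqref{eq:unfold} for each condition.
Since $\vol(K_0)/\det\Lambda\le e^3q$, condition (G1) fails with probability at most $1/4$.
The two sets in (G2) have total volume $O(\vol(K_0)/n)$, so (G2) fails with probability $O(q/n)$.

By \eqref{eq:lens} and Proposition~\ref{prop:shifts}(ii),
\[
  \E|Y(y)|\le\frac2{\det\Lambda}\sum_{a\in\cA}\vol\bigl(B\cap((1+r)B-a)\bigr)\le n^{O(1)}e^{nr+nr^2/2}.
\]
Here $nr=3\sqrt n\log n$ and $nr^2=9(\log n)^2$.
So (G3) fails with probability $o(1)$.
By Theorem~\ref{thm:rigidity}, (G4) fails with probability at most $2n^{-5}\kappa/\det\Lambda\le2/n$.

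If (G5) fails, then some residual $x$ satisfies $|2x+\lambda-a|\le2D$ with $\lambda\in\Lambda\cap2B$ and $a\in\cA\cap3B$.
For each pair $(\lambda,a)$, this confines $x$ to a ball of radius $D$.
By \eqref{eq:A-count}, the probability is at most $n^{12}(12D)^n=o(1)$.
\end{proof}

\begin{lemma}\label{lem:separated}
There are $2^n$ good targets $y$ for which the sets $Y(y)+2\Delta B$ are pairwise disjoint.
\end{lemma}

\begin{proof}
Let $y$ be good, and suppose that $Y(y')+2\Delta B$ meets $Y(y)+2\Delta B$.
Both $Y(y)$ and $\cA$ are symmetric.
So some residual of $y'$ lies in $B(w-a,4\Delta)$ with $w\in Y(y)$ and $a\in\cA\cap3B$.
By (G3), \eqref{eq:A-count}, and \eqref{eq:unfold}, such targets $y'$ have total probability at most
\[
  e^{2nr}\cdot n^44^n\cdot n^4\,25^{-n}\le4^{-n}.
\]
By Lemma~\ref{lem:good}, we can therefore choose $2^n$ good targets one after another.
\end{proof}

\section{Poisson witnesses for holes}\label{sec:witness}

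As in~\cite{LiLiu}, a witness has one Poisson point in a slot for each residual.
Here it must also leave a region empty, so that no constellation protects a residual.

For a good target $y$, put
\[
  W(y)\coloneqq\{w\in Y(y)\colon\dist(w,Z^\pm(y))\ge D/2\}
  \qquad\text{and}\qquad
  N(y)\coloneqq W(y)+(\Delta+r)B.
\]
The \emph{slot} of a residual $x\in Z(y)$ is
\[
  Q_x\coloneqq B(x,\Delta-r)\setminus N(y).
\]
We say that $y$ is \emph{witnessed} if $\Pi$ misses $N(y)$ and meets every slot $Q_x$.
This event depends only on the restriction of $\Pi$ to $Y(y)+2\Delta B\subseteq2B$.

\begin{lemma}\label{lem:hole}
If a good target $y$ is witnessed, then $y+\Lambda$ is disjoint from $K_\Pi+n^{-2}B$.
\end{lemma}

\begin{proof}
The set $W(y)$ is symmetric, so the witness gives
\begin{equation}\label{eq:marked}
  B(x,r)\subseteq\Omega\quad\text{for }x\in Z(y),
  \qquad
  B(w,r)\cap\Omega=\varnothing\quad\text{for }w\in W(y).
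\end{equation}

We first show that $B(x,r)$ misses $\cC\cup-\cC$ for every residual $x$.
Otherwise there are a sign $\varepsilon$, a constellation $(z_1,\ldots,z_m)\in\Omega^m$, and an index $i$ with $|z_i-\varepsilon x|\le r$.
For each $j$, the point $w_j\coloneqq\varepsilon x+z_j-z_i$ is within distance $r$ of $z_j$, and so it lies in $Y(y)$.
Since $z_j\in\Omega$, \eqref{eq:marked} shows that $w_j\notin W(y)$.
Thus every $z_j$ is within distance $D/2+r\le D$ of $Z^\pm(y)$.

If every $z_j$ is within distance $D$ of $\varepsilon Z(y)\subseteq(\varepsilon x+\Lambda)\cap B$, then $\varepsilon x\in M_{\Lambda,i}$.
This is excluded by (G4).
So some $z_j$ is within distance $D$ of $-\varepsilon x'$ for a residual $x'$.
But then $|x+x'-\varepsilon(z_i-z_j)|\le r+D\le2D$, which is excluded by (G5).
Together with \eqref{eq:marked}, this proves that
\begin{equation}\label{eq:removed}
  \operatorname{int}B(x,r)\subseteq U\qquad\text{for every }x\in Z(y).
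\end{equation}

Now suppose that $x\in y+\Lambda$ and $x'\in K_\Pi$ satisfy $|x-x'|\le n^{-2}$.
Since $B\subseteq4K_0$, we have $x\in(1+4n^{-2})K_0$.
By (G2), $x$ is a residual.
Then \eqref{eq:removed} gives $B(x',2r/3)\subseteq U$, and hence
\[
  x'\in K_\Pi\subseteq\conv\bigl(K_0\setminus B(x',2r/3)\bigr).
\]
By Lemma~\ref{lem:outer}, $x'\in\beta K_0$.
So $x\in(\beta+4n^{-2})K_0$, contrary to (G2).
\end{proof}

\begin{lemma}\label{lem:witness}
Every good target is witnessed with probability at least $e^{-n/2}$.
\end{lemma}

\begin{proof}
By (G3), $\mu(N(y))\le e^{2nr}\zeta(1+100r)^n\le1$.

Let $x\in Z(y)$ and $w\in W(y)$, so that $|x-w|\ge2\sqrt r$.
By the parallelogram law, $B(x,\Delta-r)\cap B(w,\Delta+r)$ lies in a ball about $(x+w)/2$ of squared radius
\[
  (\Delta+r)^2-r=(\Delta-r)^2-0.96r\le(\Delta-r)^2(1-6r).
\]
This intersection therefore occupies at most a fraction $e^{-3nr}$ of $B(x,\Delta-r)$.
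Summing over the at most $e^{2nr}$ points $w$, we get
\[
  \mu(Q_x)\ge\tfrac12\zeta(1-100r)^n\ge e^{-302nr}.
\]

There are at most $100q$ slots, and $\mu$ is nonatomic.
So we can successively choose pairwise disjoint subsets of the slots, each of measure $e^{-302nr}/(100q)$.
Each subset is met by $\Pi$ with probability at least $e^{-303nr}$.
The subsets are also disjoint from $N(y)$.
By independence, $y$ is witnessed with probability at least
\[
  \exp(-1-30300\,qnr).
\]
Since $qnr=3\cdot10^{-6}n$, this is at least $e^{-n/2}$.
\end{proof}

\begin{proposition}\label{prop:fixed}
For every $\Lambda\in\cL_q$, outside an event of probability at most $\exp(-e^{n/6})$ one has
\[
  \Lambda+K_\Pi+n^{-2}B\ne\R^n.
\]
\end{proposition}

\begin{proof}
The $2^n$ targets from Lemma~\ref{lem:separated} are witnessed independently.
By Lemma~\ref{lem:witness}, the probability that none is witnessed is at most $\exp(-2^ne^{-n/2})\le\exp(-e^{n/6})$.
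A witnessed target is uncovered by Lemma~\ref{lem:hole}.
\end{proof}

\section{From one lattice to all lattices}\label{sec:net}

The margin $n^{-2}$ in Proposition~\ref{prop:fixed} allows us to round bases.
This is the net argument of Li and Liu~\cite{LiLiu}, adapted to our normalization.

\begin{proposition}\label{prop:uniform}
With probability $1-o(1)$, every lattice $\Lambda$ with $\Lambda+K_\Pi=\R^n$ satisfies $\det\Lambda<d/q$.
\end{proposition}

\begin{proof}
Let $\Lambda\in\cL_q$.
The lattice vectors defining the facets of its Voronoi cell span $\R^n$ and have length at most $2$.
So all successive minima $\lambda_i(\Lambda)$ are at most $2$.
Every lattice has a basis whose $i$th vector has length at most $\max\{1,i/2\}\lambda_i(\Lambda)$; see~\cite[Chapter~V, Lemma~8]{Cassels}.
Fix such a basis matrix $G_\Lambda$.
Its entries lie in $[-n,n]$, and its operator norm is at most $n^{3/2}$.
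Since $\det\Lambda\ge n^{-4}\kappa\ge n^{-n}$,
\[
  \|G_\Lambda^{-1}\|_{\mathrm{op}}\le\frac{\|G_\Lambda\|_{\mathrm{op}}^{n-1}}{\det\Lambda}\le n^{3n}.
\]

Partition $[-n,n]^{n\times n}$ into cubes of side $n^{-3n-3}$.
From each cube that contains some $G_\Lambda$, select one such lattice.
This selects $\exp(O(n^3\log n))$ members of $\cL_q$, independently of $\Pi$.
With probability $1-o(1)$, the conclusion of Proposition~\ref{prop:fixed} holds for all of them.

On this event, suppose that $\Lambda+K_\Pi=\R^n$ and $\det\Lambda\ge d/q$.
Since $K_\Pi\subseteq B$, we have $\Lambda\in\cL_q$.
Let $\Lambda'$ be the lattice selected from the cube of $G_\Lambda$, and put $T\coloneqq G_{\Lambda'}G_\Lambda^{-1}$.
Then $T\Lambda=\Lambda'$ and
\[
  \|T-I\|_{\mathrm{op}}\le n\cdot n^{-3n-3}\cdot n^{3n}=n^{-2}.
\]
It follows that
\[
  \R^n=T(\Lambda+K_\Pi)\subseteq\Lambda'+K_\Pi+n^{-2}B,
\]
which is impossible for a selected lattice.
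\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:body}]
Choose a realization of $\Pi$ for which $\vol(K_\Pi)\ge d/2$ and the conclusion of Proposition~\ref{prop:uniform} holds.
Put $K\coloneqq K_\Pi$.
By Proposition~\ref{prop:cover}, $K$ is an origin-symmetric convex body, and the $m$ cosets $t_j+\Gamma$ give a covering by translates of $K$.
By Lemma~\ref{lem:outer},
\[
  \theta_T(K)\le\frac{m\vol(K)}d\le e^3m=O\bigl(n^{1/3}(\log n)^2\bigr).
\]
Every covering lattice for $K$ has determinant less than $d/q$.
Therefore
\[
  \theta_L(K)\ge\frac{q\vol(K)}d\ge\frac q2=\frac{\sqrt n}{2\cdot10^6\log n}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Dividing the two bounds in Theorem~\ref{thm:body} gives the first inequality, and the second holds by definition.
For the third, every convex body $K\subseteq\R^n$ satisfies $\theta_T(K)\ge1$ and, by~\cite[Theorem~1.2]{LiLiu}, $\theta_L(K)\le Cn\log n\,(\log\log n)^{10/3+o(1)}$.
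\end{proof}

\end{document}
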